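\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}\newcommand{\A}{\mathcal A}\newcommand{\cP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}\newcommand{\pa}{\partial}
\newcommand{\sS}{\mathsf S}\newcommand{\sfp}{\mathsf p}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
\newcommand{\bu}{\mathbf u}\newcommand{\ba}{\mathbf a}\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}\newcommand{\bn}{\mathbf n}\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}\newcommand{\dd}{\,\mathrm d}
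\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Multi-Time Hirota--Miwa and KP Equations for Arbitrary Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This work extends the matrix equations known for equal-time distributions in
the KPZ universality class to arbitrary space-time points and arbitrary initial
data. For the KPZ fixed point started from any upper semicontinuous profile of
subquadratic growth, we write every joint distribution as a contour integral of
a Fredholm determinant. We then show that the logarithmic derivative of this
determinant is the trace of a solution of the matrix KP equation. Multi-time
formulas were previously available for compactly supported profiles and a few
special ones, and multi-time equations for the narrow wedge. For eight particle
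models we prove the corresponding non-abelian Hirota--Miwa equations. They hold
at every lattice vertex, with no resolvent hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations for KPZ distributions: state of the art}

The KPZ fixed point \cite{MQR21} is the Markov process that describes the
large-scale fluctuations of one-dimensional random growth. Its distributions
at a fixed time are tied to classical integrable systems. Quastel and Remenik
\cite{QR22} derived the matrix KP equation for them, and Matetski, Quastel and
Remenik \cite{MQR22} found the non-abelian Toda lattice for polynuclear growth.
Rodriguez \cite{Rod25,Rod26} gave a common framework for results of this kind.
The main theorem of \cite[Theorem~1.5]{Rod26} attaches a closed equation to each
of eighteen models, by a Darboux transformation of the non-abelian Hirota--Miwa
system or one of its limits. In all these results the observation points lie on
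one time slice (one row, for last passage models). For the fixed point,
\cite{Rod26} also takes the initial data to be one-sided.

At several times, the known formulas are contour integrals of determinants.
For the fixed point they were found by Johansson and Rahman \cite{JR21} and Liu
\cite{Liu22} for the narrow wedge, and in \cite{Liu22} for flat data; see
\cite{Rah25,LLY26} for Brownian and half-Brownian data. Liao and Liu \cite{LL25}
treated all compactly supported profiles, and left the general upper
semicontinuous case open. Baik, Prokhorov and Silva \cite{BPS23} showed that the
narrow wedge determinant is governed by matrix KP. We know of no multi-time
equation for other initial data, or for a particle model before scaling.

\subsection{Main results of this work}

Let $\mathrm{UC}$ be the set of upper semicontinuous functions
$h\colon\R\to[-\infty,\infty)$ with $h\not\equiv-\infty$ and
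$\limsup_{|y|\to\infty}h(y)/y^2\le0$. These are the profiles from which the
fixed point stays finite for all time. In terms of the directed landscape
$\mathcal L$ \cite{DOV22}, the fixed point is given by (see \cite{NQR20})
\[
\hh(t,x)=\sup_y\{h(y)+\mathcal L(y,0;x,t)\}.
\]
Throughout, $z\in(\C\setminus\{0\})^m$ is an auxiliary parameter, and $\oint\cdots\dd\mu$ denotes
integration against $\prod_k\frac{\dd z_k}{2\pi\mathrm i\,z_k(1-z_k)}$ over the
circles $|z_k|=\frac12$. We write $\pa_\bt=\sum_k\pa_{t_k}$, and likewise
$\pa_\bx$ and $\pa_\ba$.

\begin{theorem}[KPZ fixed point]\label{thm:FP}
Let $h\in\mathrm{UC}$ and $\ba\in\R^m$. Let $(t_1,x_1),\dots,(t_m,x_m)$ be distinct points
of $(0,\infty)\times\R$ in lexicographic order, and let $D$ be the Fredholm
determinant \eqref{eq:D}.
\begin{enumerate}
\item[(i)] $\displaystyle\PP\bigl(\hh(t_k,x_k)\le a_k,\ 1\le k\le m\bigr)=\oint D\dd\mu$.
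\item[(ii)] The $m\times m$ matrix $\A$ of \eqref{eq:A}, which is defined for
all $z$ outside a proper analytic subset, satisfies
$\pa_\ba\log D=\operatorname{tr}\A$ and
\begin{equation}\label{eq:KP}
\pa_\bt\pa_\ba\A+\tfrac14\pa_\bx^2\A+\tfrac1{12}\pa_\ba^4\A
+\tfrac12\pa_\ba(\pa_\ba\A)^2+\tfrac12[\pa_\ba\A,\pa_\bx\A]=0.
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) settles the case left open in \cite{LL25}. When all the times are
equal the integral is the value of $D$ at $z=0$, and one recovers the setting
of \cite{QR22}.

For particle models, a vertex is a triple of $m$-vectors $\bu=(\bt,\ba,\bn)$,
and $T\bu=(\bt,\ba+\one,\bn)$.

\begin{theorem}[Particle models]\label{thm:PM}
Consider any model of \S\ref{sec:cat}, started from any configuration
$y_1>\dots>y_N$. Let $\tau$ be the determinant \eqref{eq:tau} and $\M$ the
$m\times m$ matrix \eqref{eq:M}.
\begin{enumerate}
\item[(i)] For $0\le t_1\le\dots\le t_m$, $1\le n_k\le N$ and $\ba\in\Z^m$,
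\[
\PP_y\bigl(Y_{n_k}(t_k)>a_k,\ 1\le k\le m\bigr)=\oint\tau\dd\mu .
\]
If $n_1\ge\dots\ge n_m$, then $\tau$ is a polynomial in $z$ and the integral is its value at $z=0$.
\item[(ii)] At every vertex, $\det\M(\bu)=\tau(T^{-1}\bu)/\tau(\bu)$ and $\M$
satisfies the equation listed in \S\ref{sec:cat}. These are identities between
rational functions of $z$.
\end{enumerate}
\end{theorem}

Formulas of type (i) are known for TASEP with general initial data
\cite{Liu22,Lia22}. The new content is (ii), together with a form of (i) that
leads to Theorem~\ref{thm:FP}.

The equal-time theory of \cite{Rod26} links the observation points by a
triangular propagator. At unequal times the propagator is no longer triangular,
but its commutator with the threshold shift still has rank at most $m$. We show
that this property suffices for the Darboux transformation. The use of such
displacement identities goes back to \cite{KKM79}, and finite-rank commutators
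are a known source of KP solutions \cite{KG01}.

Two limits of the results should be noted. As in \cite{BPS23}, the equations
govern the integrand; we do not obtain a closed equation for the probability
itself at time-like points. Also, we do not treat the inhomogeneous, Brownian or
positive-temperature models of \cite{Rod26}, nor the further equations of
\cite{BPS23}, such as those in which only some of the points move.

\subsection{Catalogue of equations}\label{sec:cat}

Let $0<p<1$ and $q=1-p$. The discrete-time models satisfy
\begin{equation}\label{eq:HM}
\bigl(c\,\M(TS_1\bu)^{-1}-\lambda\,\M(TS_2\bu)^{-1}\bigr)\M(S_1S_2\bu)
=\M(T\bu)^{-1}\bigl(c\,\M(S_2\bu)-\lambda\,\M(S_1\bu)\bigr)
\end{equation}
with the following data. The function $\varphi$ is used in \S\ref{sec:PM}.
\[
\begin{array}{lllll}
\toprule
\text{Model}&\varphi(w)&S_1\bu&S_2\bu&(c,\lambda)\\ \midrule
\text{Right Bernoulli}&q+p/w&(\bt,\ba,\bn+\one)&(\bt+\one,\ba+\one,\bn)&(q,-p)\\
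\text{Left Bernoulli}&q+pw&(\bt,\ba,\bn+\one)&(\bt+\one,\ba,\bn)&(p,-q)\\
\text{Parallel TASEP}&q+p/w&(\bt+\one,\ba,\bn+\one)&(\bt+\one,\ba+\one,\bn)&(q,-p)\\
\text{Right geometric}&p/(1-q/w)&(\bt,\ba,\bn+\one)&(\bt-\one,\ba+\one,\bn)&(1/p,q/p)\\
\text{Left geometric}&p/(1-qw)&(\bt,\ba,\bn+\one)&(\bt-\one,\ba,\bn)&(-q/p,-1/p)\\
\bottomrule
\end{array}
\]
Geometric last passage percolation with boundary is the last row after a change
of variables (\S\ref{sec:reform}). In continuous time,
$S_1\bu=(\bt,\ba,\bn+\one)$. TASEP, with $\varphi=e^{1/w-1}$, satisfies
\begin{equation}\label{eq:TASEP}
(\M^{-1}\pa_\bt\M)(TS_1\bu)-(\M^{-1}\pa_\bt\M)(T\bu)
=\M(T\bu)^{-1}\M(S_1\bu)-\M(T^2\bu)^{-1}\M(TS_1\bu),
\end{equation}
and Push-TASEP, with $\varphi=e^{w-1}$, satisfies
\begin{equation}\label{eq:Push}
\pa_\bt\bigl(\M(T\bu)^{-1}\M(S_1\bu)\bigr)
=\M(T\bu)^{-1}\M(\bu)-\M(TS_1\bu)^{-1}\M(S_1\bu).
\end{equation}
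These are equations 1, 3--7, 13 and 14 of the catalogue in \cite{Rod26}, with
the common time replaced by a vector of times.

\section{The Displacement Framework}

\subsection{Darboux transformations}

We use the Darboux theorems of \cite{Rod26} in the following special cases. Here
$E$ and $H$ are vector spaces, and $\Psi\colon E\to H$, $\Phi\colon H\to E$,
$K\colon H\to H$ are linear maps depending on a vertex, with $I-K$ invertible.

\begin{theorem}[{\cite[Theorems 2.5 and 5.5]{Rod26}}]\label{thm:Darboux}
\textup{(a)} Let $T,S_1,S_2$ be commuting invertible shifts and let
$c_i,\lambda_i$ be scalars. Suppose that for $i=1,2$,
\begin{gather*}
\Psi(S_i\bu)=c_i\Psi(T\bu)-\lambda_i\Psi(\bu),\qquad
\Phi(T\bu)=c_i\Phi(S_i\bu)-\lambda_i\Phi(TS_i\bu),\\
K(T\bu)-K(\bu)=\Psi(T\bu)\Phi(T\bu),\qquad
K(S_i\bu)-K(\bu)=c_i\Psi(T\bu)\Phi(S_i\bu).
\end{gather*}
Then $\M=I+\Phi(I-K)^{-1}\Psi$ is invertible, and
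$\M_i(\bu)=c_i\M(T\bu)^{-1}\M(S_i\bu)$ satisfy
\[
\lambda_2[\M_1(\bu)-\M_1(S_2\bu)]+\lambda_1[\M_2(S_1\bu)-\M_2(\bu)]=0 .
\]
\textup{(b)} Suppose that $\Psi,\Phi,K$ depend smoothly on $(t,x,a)$, and that
\begin{gather*}
\Psi_x=\Psi_{aa},\quad\Phi_x=-\Phi_{aa},\quad
\Psi_t=-\tfrac13\Psi_{aaa},\quad\Phi_t=-\tfrac13\Phi_{aaa},\\
K_a=-\Psi\Phi,\quad K_x=\Psi\Phi_a-\Psi_a\Phi,\quad
K_t=\tfrac13(\Psi_{aa}\Phi-\Psi_a\Phi_a+\Psi\Phi_{aa}).
\end{gather*}
Then $\A=\Phi(I-K)^{-1}\Psi$ satisfies \eqref{eq:KP} in $(t,x,a)$.
\end{theorem}

The equation in (a) is the non-abelian Hirota--Miwa equation up to a gauge
transformation \cite[\S2.3]{Rod26}.

\subsection{A non-triangular propagator}\label{sec:prop}

Fix $\rho\ge1$. Let $\mathcal E$ be the space of smooth functions
$[0,\infty)\to\C^m$ that are $O(e^{-\rho u})$ together with all derivatives. Let
$\kappa_\pm$ be smooth, strictly lower-triangular $m\times m$ matrix functions on
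$\R$ with
\begin{equation}\label{eq:kbound}
|\kappa_\pm^{(j)}(u)|\le C_je^{-\rho u-|u|},\qquad u\in\R,\ j\ge0 .
\end{equation}
The operators $W_\pm f=f+\int_0^\infty\kappa_\pm(\cdot-v)f(v)\dd v$ are
bijections of $\mathcal E$, since their Neumann series terminate. For a matrix
kernel $X(u,v)$, write $X^\natural=W_+^{-1}X(W_-^{-1})^\top$. This means that
$W_+^{-1}$ acts on the columns in the variable $u$, and $W_-^{-1}$ acts on the rows in the
variable $v$. The bound $X=O(e^{-\rho(u+v)})$ passes to $X^\natural$. Set
\begin{equation}\label{eq:H}
\mathbf H(u,v)=\int_0^\infty\kappa_+(u+s)\kappa_-(v+s)^\top\dd s,\qquad
M=\mathbf H^\natural,\qquad D_0=\det(I+M)_{L^2(\R_+)^m}.
\end{equation}
The operator $M$ is a product of two Hilbert--Schmidt operators, and it maps $L^2$ into
$\mathcal E$, as does $M^\top$. When $D_0\ne0$, define the \emph{propagator}
\[
\mathcal G(f,g)=\int_0^\infty(W_-^{-1}g)^\top(I+M)^{-1}W_+^{-1}f\dd u,\qquad f,g\in\mathcal E .
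\]

\begin{lemma}\label{lem:disp}
There are linear maps $\alpha,\beta\colon\mathcal E\to\C^m$, bounded for the
norm $\sup_ue^{\rho u}|f(u)|$ and depending only on $\kappa_\pm$, such that
\begin{equation}\label{eq:disp}
\mathcal G(f',g)+\mathcal G(f,g')=-\beta(g)^\top\alpha(f).
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives $(W_\pm f)'=W_\pm f'+\kappa_\pm f(0)$. With
$\pi_\pm=W_\pm^{-1}\kappa_\pm$, this reads
\begin{equation}\label{eq:Wder}
W_\pm^{-1}f'=(W_\pm^{-1}f)'+\pi_\pm\,(W_\pm^{-1}f)(0).
\end{equation}
Let $A_\pm(\cdot,s)=W_\pm^{-1}\kappa_\pm(\cdot+s)$. Then $A_\pm(u,0)=\pi_\pm(u)$,
and \eqref{eq:Wder} gives $\pa_sA_\pm=\pa_uA_\pm+\pi_\pm(u)A_\pm(0,s)$. Since
$M(u,v)=\int_0^\infty A_+(u,s)A_-(v,s)^\top\dd s$,
\begin{equation}\label{eq:Mder}
(\pa_u+\pa_v)M(u,v)=-\pi_+(u)\pi_-(v)^\top-\pi_+(u)M(0,v)-M(u,0)\pi_-(v)^\top .
\end{equation}
Put $F=W_+^{-1}f$, $G=W_-^{-1}g$, $X=(I+M)^{-1}F$ and $Y=(I+M^\top)^{-1}G$, all
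in $\mathcal E$. Let $\xi=\int\pi_-^\top X$ and $\eta=\int\pi_+^\top Y$. By
\eqref{eq:Wder}, the left side of \eqref{eq:disp} is
\[
\int(Y^\top X)'+\iint Y(u)^\top(\pa_u+\pa_v)M(u,v)X(v)+\eta^\top F(0)+G(0)^\top\xi .
\]
By \eqref{eq:Mder}, the double integral is
$-\eta^\top\xi-\eta^\top(F(0)-X(0))-(G(0)-Y(0))^\top\xi$. The total is
$-(Y(0)-\eta)^\top(X(0)-\xi)$. Take $\alpha(f)=X(0)-\xi$ and $\beta(g)=Y(0)-\eta$.
\end{proof}

\section{Discrete Particle Models}\label{sec:PM}

\head{System description.}
The particles $Y_1>\dots>Y_N$ move on $\Z$, and $Y_0=+\infty$. One time step takes $Y$
to $Y'$, where $Y_j'$ equals
\begin{align*}
&\min(Y_j+\xi_j,\,Y'_{j-1}-1)&&\text{for right Bernoulli jumps,}\\
&\min(Y_j-\xi_j,\,Y'_{j-1}-1)&&\text{for left Bernoulli jumps,}\\
&\min(Y_j+\xi_j,\,Y_{j-1}-1)&&\text{for parallel TASEP and right geometric jumps,}\\
&\min(Y_j,\,Y'_{j-1}-1)-\xi_j&&\text{for left geometric jumps.}
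\end{align*}
The $\xi_j$ are independent. They satisfy $\PP(\xi_j=k)=pq^k$, $k\ge0$, in the geometric
models, and are Bernoulli$(p)$ otherwise. TASEP and Push-TASEP at time $t$ are
the limits of the right and left Bernoulli models after $L\to\infty$ steps with $p=t/L$.

\head{Determinant formula.}
Let $d=1-w$ and $\Sigma=\{0\}$, with two exceptions. For right geometric jumps
take $\Sigma=\{0,q\}$. For parallel TASEP take $d=(1-w)/\varphi$ and
$\Sigma=\{0,-p/q\}$.

We work with functions of $w$ that are holomorphic off a finite set and have at
worst a pole at $1$. Let $\sfp f$ be the sum of the principal parts of $f$ at
the points of $\Sigma$, and $\operatorname{res}f$ the sum of the residues
there. Let $\ell_i(f)$ be the coefficient of $(1-w)^{-i}$ in the expansion of $f$
at $1$. Define
\begin{equation}\label{eq:P}
f_j(y)=w^{-y}d^{-j},\qquad E_k=w^{a_k}d^{n_k}\varphi^{t_k},\qquad
\cP_k=1+(z_k^{-1}-1)E_k^{-1}\sfp E_k,
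\end{equation}
where $E_k$ acts by multiplication. With $\cP=\cP_m\cdots\cP_1$, set
\begin{equation}\label{eq:tau}
Z=\bigl[\ell_i(\cP f_j(y_j))\bigr]_{i,j=1}^N,\qquad
\tau=z_1^{n_1}\cdots z_m^{n_m}\det Z .
\end{equation}
These definitions make sense at every vertex. The matrix $[\ell_i(f_j(y_j))]$ is
unitriangular. Hence $\det Z=1$ at $z=\one$, and $Z$ is invertible over $\C(z)$.

\head{References.}
The vector $\be_y$ below is the Bethe wave function of Sch\"utz \cite{Sch97}, and
Lemma~\ref{lem:evol} is a form of the determinantal transition rules of
\cite{Sch97,DW08}. Lemma~\ref{lem:cut} recasts Johansson's method of summing by
parts and counting particles with a contour integral \cite{Joh19,JR21}.

\subsection{Proof of the determinant formula}

Let $\be_y=f_1(y_1)\wedge\dots\wedge f_N(y_N)$, viewed as an antisymmetric
function of $N$ variables. For an operator $A$, let $A^\wedge$ denote its action
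on all $N$ factors.

In the three Bernoulli models every expectation below is a finite sum. In the
others the positions have exponential tails, so the expectations converge
locally uniformly when the variables are near the unit circle and away from $1$.
For these models $\sfp$ and $\ell_i$ act, on the functions that occur, by contour
integrals in that region. They therefore commute with the expectations.

\begin{lemma}\label{lem:evol}
$\E_y[\be_{Y(t)}]=(\varphi^t)^\wedge\be_y$.
\end{lemma}

\begin{proof}
It suffices to treat one step of the discrete-time models; the continuous-time
identities follow in the limit. When $d=1-w$ we have
\begin{equation}\label{eq:fdiff}
f_j(y)-f_j(y-1)=f_{j-1}(y).
\end{equation}

\step{Right and left Bernoulli jumps.}
Condition on $Y'_1,\dots,Y'_{j-1}$. If particle $j$ is unconstrained, the mean of
$f_j(Y_j')$ is $\varphi f_j(y_j)$. Otherwise $Y'_j=Y'_{j-1}-1$, which equals $y_j$ or
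$y_j-1$ respectively. By \eqref{eq:fdiff}, $\varphi f_j(y_j)-f_j(Y'_j)$ is then a
multiple of the preceding factor $f_{j-1}(Y'_{j-1})$, and it drops out of the wedge
product. Take expectations in the order $j=N,\dots,1$.

\step{Parallel TASEP and right geometric jumps.}
The $Y'_j$ are independent. The difference $\varphi f_j(y_j)-\E f_j(Y'_j)$ vanishes for $j=1$, and for $j>1$ it is a
multiple of $(\varphi-1)f_j(y_{j-1}-1)$; in the geometric case this is
memorylessness. In both models $\varphi-1$ is a multiple of $\varphi d/w$. So the
difference is a multiple of $\varphi f_{j-1}(y_{j-1})$, and it again drops out.

\step{Left geometric jumps.}
Let $\Omega_j(r)=\bigwedge_{i\ge j}f_i(\min(y_i,r-(i-j+1)))$. We show by downward
induction on $j$ that
\[
\E\Bigl[\bigwedge_{i\ge j}\varphi^{-1}f_i(Y_i')\Bigm|Y'_{j-1}=r\Bigr]=\Omega_j(r).
\]
The case $j=1$, $r=\infty$ is the lemma. Let $s=\min(y_j,r-1)$. Since
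$p\varphi^{-1}f_j(y)=f_j(y)-qf_j(y-1)$, the induction hypothesis and summation by
parts turn the left side into
\[
f_j(s)\wedge\Omega_{j+1}(s)+\sum_{y<s}q^{s-y}f_j(y)\wedge\bigl[\Omega_{j+1}(y)-\Omega_{j+1}(y+1)\bigr].
\]
The first term is $\Omega_j(r)$. As $y_i+i$ is nonincreasing, the factors in
which $\Omega_{j+1}(y+1)$ and $\Omega_{j+1}(y)$ differ form an initial segment. By
\eqref{eq:fdiff}, each of these factors changes by the factor preceding it in
$f_j(y)\wedge\Omega_{j+1}(y)$. Every term of the sum therefore vanishes.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $1\le n\le N$, $E=w^ad^n$ and $Q=1+(z^{-1}-1)E^{-1}\sfp E$, with a single variable $z$. Then
$\oint z^nQ^\wedge\be_y\dd\mu=\one_{y_n>a}\,\be_y$.
\end{lemma}

\begin{proof}
We have $Ef_j(y_j)=w^{a-y_j}d^{n-j}$. Suppose $y_n>a$. For $j\le n$ we have
$y_j\ge y_n+n-j$, so this function has all its poles in $\Sigma$ and vanishes at
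infinity. Thus $Qf_j(y_j)=z^{-1}f_j(y_j)$ for $j\le n$, and $z^nQ^\wedge\be_y$ is a
polynomial in $z^{-1}$. The integral of such a polynomial is its value at $z=1$,
here $\be_y$.

Suppose $y_n\le a$. For $j\ge n$ we have $a-y_j\ge j-n$, so the function is
holomorphic on $\Sigma$ and $Qf_j(y_j)=f_j(y_j)$. Then $z^nQ^\wedge\be_y$ is a
polynomial in $z$ that vanishes at $0$, and its integral is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PM}(i)]
Let $\mathbf v_k=\E_y\bigl[\be_{Y(t_k)}\prod_{l\le k}\one_{Y_{n_l}(t_l)>a_l}\bigr]$,
with $t_0=0$. The Markov property and the two lemmas give
\[
\mathbf v_k=\oint z_k^{n_k}\bigl(\varphi^{t_k}\cP_k\varphi^{-t_{k-1}}\bigr)^\wedge\mathbf v_{k-1}\dd\mu(z_k).
\]
Hence $\mathbf v_m=\oint z_1^{n_1}\cdots z_m^{n_m}(\varphi^{t_m}\cP)^\wedge\be_y\dd\mu$. Apply
$\ell_1\wedge\dots\wedge\ell_N$, which equals $1$ on every $\be_{y'}$. The functions
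$\cP f_j(y_j)$ have poles of order at most $N$ at $1$, and $\varphi(1)=1$. So the factor
$\varphi^{t_m}$ acts unitriangularly on their principal parts and can be dropped.

Now let $n_1\ge\dots\ge n_m$. Functions in the range of
$\cP_m\cdots\cP_{k+1}E_k^{-1}\sfp$ have poles of order at most $n_k$ at $1$.
Only the first $n_k$ rows of $Z$ depend on $z_k$, so $\tau$ is a polynomial in $z$.
\end{proof}

\subsection{Multipoint equation}

From $w\sfp f-\sfp(wf)=\operatorname{res}f$ and the Leibniz rule for commutators,
\begin{equation}\label{eq:comm}
w\cP-\cP w=\sum_{k=1}^m\beta_k\,\alpha_k(\cdot),
\end{equation}
where $\beta_k=(z_k^{-1}-1)\cP_m\cdots\cP_{k+1}E_k^{-1}$ is a function and
$\alpha_k(f)=\operatorname{res}(E_k\cP_{k-1}\cdots\cP_1f)$ is a functional. Define
\begin{equation}\label{eq:M}
\Psi_{jk}=\alpha_k\bigl(w^{-1}f_j(y_j)\bigr),\qquad\Phi_{ki}=\ell_i(\beta_k),\qquad
K=I-Z^\top,\qquad\M=I+\Phi(I-K)^{-1}\Psi .
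\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:PM}(ii)]
Each shift $S$ multiplies all the $E_k$ by one function $r$, and so acts by
\begin{equation}\label{eq:cov}
\cP\mapsto r^{-1}\cP r,\qquad\alpha_k\mapsto\alpha_k(r\,\cdot),\qquad\beta_k\mapsto r^{-1}\beta_k .
\end{equation}
The multipliers of $T$, $S_1$ and $S_2$ are $w$, $1-w$ and $cw-\lambda$. We check
the hypotheses of Theorem~\ref{thm:Darboux}(a) over $\C(z)$ for a general
$r=cw-\lambda$. The recurrence for $\Psi$ follows from \eqref{eq:cov}. The recurrence
for $\Phi$ is the identity $w^{-1}=cr^{-1}-\lambda(wr)^{-1}$. By \eqref{eq:comm},
\[
r^{-1}\cP r-\cP=-c\sum_kr^{-1}\beta_k\,\alpha_k(\cdot),
\]
which gives $K(S\bu)-K(\bu)=c\Psi(T\bu)\Phi(S\bu)$. The case $r=w$ is the condition for $T$, and with
Sylvester's identity it gives the formula for $\det\M$.
Theorem~\ref{thm:Darboux}(a), with $(c_1,\lambda_1)=(-1,-1)$ and
$(c_2,\lambda_2)=(c,\lambda)$, is now \eqref{eq:HM}.

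The argument applies to any affine multiplier. For TASEP take
$r=w(1+\delta(w^{-1}-1))$, and for Push-TASEP take $r=1+\delta(w-1)$. By
\eqref{eq:cov}, $Z$, $\Psi$ and $\Phi$ are smooth in $\delta$. To first order,
$S_2$ acts as $T(1+\delta\pa_\bt)$ and $1+\delta\pa_\bt$ respectively. The terms of
order $\delta$ in \eqref{eq:HM} are \eqref{eq:TASEP} and \eqref{eq:Push}.
\end{proof}

\section{The KPZ Fixed Point}\label{sec:FP}

\head{Fredholm determinant formula.}
For $t>0$, or for $t=0<x$, let
\[
\sS_{t,x}(u)=\frac1{2\pi\mathrm i}\int_{r+\mathrm i\R}e^{t\zeta^3/3+x\zeta^2-u\zeta}\dd\zeta,\qquad tr+x>0 .
\]
These functions form a convolution semigroup and satisfy $\pa_x\sS=\pa_u^2\sS$ and
$\pa_t\sS=-\frac13\pa_u^3\sS$. The function $\sS_{0,x}$ is the heat kernel. If $r\ge0$ and
$tr+x\ge c>0$, the integrand has Gaussian decay along the contour, so
\begin{equation}\label{eq:Sbound}
|\pa_u^j\sS_{t,x}(u)|\le C_{j,c}(1+r)^je^{tr^3/3+xr^2-ur}.
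\end{equation}

Let $B$ be a Brownian motion with diffusion coefficient $2$, started at $b$. Define
\begin{gather*}
\sigma_+=\inf\{y\ge0:B(y)\le h(y)\},\qquad\sigma_-=\inf\{y>0:B(y)\le h(-y)\},\\
\sS^\pm_{t,x}(u,b)=\E_b\bigl[\sS_{t,\pm x-\sigma_\pm}(u-B(\sigma_\pm))\one_{\sigma_\pm<\infty}\bigr].
\end{gather*}
The initial data enter only through the kernel
\begin{multline}\label{eq:Kh}
K^h(t,x,u;t',x',v)=\int_\R\Bigl[\sS^+_{t,x}(u,b)\sS_{t',-x'}(v-b)
+\sS_{t,x}(u-b)\sS^-_{t',x'}(v,b)\\
-\sS^+_{t,x}(u,b)\sS^-_{t',x'}(v,b)\Bigr]\dd b .
\end{multline}

Let $\sA$ and $\sB$ be the lower and upper unitriangular matrices with, for $l<k$,
\begin{equation}\label{eq:AB}
\sA_{kl}=1-z_k,\qquad
\sB_{lk}=\one_{t_l<t_k}(z_l^{-1}-1)\prod_{j>l:\ t_j<t_k}z_j^{-1},
\end{equation}
and let $\nu_k=\prod_{j:\,t_j<t_k}z_j^{-1}$. For $l<k$, set
\[
\kappa_+(u)_{kl}=\sA_{kl}\,\sS_{t_k-t_l,\,x_k-x_l}(a_k-a_l+u),\qquad
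\kappa_-(u)_{kl}=\sB_{lk}\,\sS_{t_k-t_l,\,x_l-x_k}(a_k-a_l+u),
\]
with $\kappa_-(u)_{kl}=0$ if $t_k=t_l$. Taking $r=\rho\pm1$ in \eqref{eq:Sbound}
shows that \eqref{eq:kbound} holds for all large $\rho$. Finally, in the notation of
\S\ref{sec:prop},
\begin{gather}
\mathbf K(u,v)_{kl}=(1-z_k)\,\nu_l\,K^h(t_k,x_k,a_k+u;\,t_l,x_l,a_l+v),\notag\\
D=\det\bigl(I+(\mathbf H-\mathbf K)^\natural\bigr)_{L^2(\R_+)^m}.\label{eq:D}
\end{gather}

\begin{remark}
If $t_k=t_m$, then $D$ is entire in $z_k$, and the integral over $z_k$ sets
$z_k=0$. When all the times agree we have $\kappa_-=0$, and the formula becomes
$\det(I-W_+^{-1}\mathbf K)$ at $z=0$. This is the extended-kernel determinant of
\cite{MQR21} with its triangular part factored out.
\end{remark}

\head{References.}
For $t=t'$, \eqref{eq:Kh} is the Brownian scattering kernel of \cite{MQR21}. The
route through finitely many narrow wedges follows \cite{LL25}, where it is also
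suggested that a real-space formula might reach general profiles. We use no
earlier multi-time formula, and we do not compare $D$ with the determinants of
\cite{Liu22,LL25}.

\subsection{Seed data}

\begin{lemma}\label{lem:seed}
Let $(t,x)$ range over a compact subset of $(0,\infty)\times\R$, and let $u\ge u_0$.
For every large $R$ and every $j\ge0$,
\[
|\pa_u^j\sS^\pm_{t,x}(u,b)|\le Ce^{-Ru-R|b|}.
\]
The same $C$ serves for all profiles bounded above by $h$. Moreover,
$\pa_x\sS^\pm=\pm\pa_u^2\sS^\pm$ and $\pa_t\sS^\pm=-\frac13\pa_u^3\sS^\pm$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_\pm$, and take $R$ with $tR-|x|\ge1$. Choose $\delta>0$ with
$\delta t\le\frac13$ on the compact set. Since $h(y)\le C+\delta y^2$, we have
$B(\sigma)\le C+\delta\sigma^2$. Apply \eqref{eq:Sbound} with $r=R+\sigma/t$. The
exponent is
\[
-\frac{2\sigma^3}{3t^2}+O(1+\sigma^2)-R(u-B(\sigma))+(B(\sigma)-u)\frac\sigma t
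\le C-\frac{\sigma^3}{4t^2}-Ru+RB(\sigma).
\]
Also $B(\sigma)\le-|B(\sigma)|+2(C+\delta\sigma^2)$. Hence
\begin{equation}\label{eq:integrand}
|\pa_u^j\sS_{t,\pm x-\sigma}(u-B(\sigma))|\le Ce^{-Ru-R|B(\sigma)|-R^2\sigma}.
\end{equation}
Optional stopping for the positive martingales $e^{\pm RB(y)-R^2y}$ gives
$\E_b[e^{-R|B(\sigma)|-R^2\sigma}\one_{\sigma<\infty}]\le e^{-R|b|}$. The bound
\eqref{eq:integrand} also allows differentiation under the expectation.
\end{proof}

Fix a large $\rho$ and let $\omega(b)=e^{-(\rho+1)|b|}$. For
$\xi=(b,i)\in\mathcal X=\R\times\{1,2\}$, let $\psi_\xi(t,x,u)$ and $\phi_\xi(t,x,u)$ be the
$i$th entries of
\[
\bigl(\omega^{-1}\sS^+_{t,x}(u,b),\ \omega\,\sS_{t,x}(u-b)\bigr),\qquad
\bigl(\omega\,[\sS_{t,-x}(u-b)-\sS^-_{t,x}(u,b)],\ \omega^{-1}\sS^-_{t,x}(u,b)\bigr).
\]
By \eqref{eq:Sbound} and Lemma~\ref{lem:seed} with $R=\rho+2$, these functions and
their derivatives in $t,x,u$ are $O(e^{-\rho u-|b|})$. We have
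\begin{equation}\label{eq:factor}
K^h(t,x,u;t',x',v)=\int_{\mathcal X}\psi_\xi(t,x,u)\,\phi_\xi(t',x',v)\dd\xi .
\end{equation}
Thus $\mathbf K^\natural$ is $O(e^{-\rho(u+v)})$ and is a product of two
Hilbert--Schmidt operators. In particular $D$ is well defined and holomorphic in $z$.

\subsection{Kernel reformulation}\label{sec:reform}

In this subsection and the next, $h$ is finite only at $y_1>\dots>y_J$. We use left
geometric jumps with $q=\frac14$, so that $\varphi=3/(4-w)$. The field
$G(t,n)=-Y_n(t)-n$ obeys the last passage recursion
$G(t,n)=\max(G(t-1,n),G(t,n-1))+\xi$. For small $\epsilon>0$, attach to a triple
$(t,x,a)$ the integers
\[
\hat t=\lfloor t\epsilon^{-3}/6\rfloor,\qquad
\hat n=\hat t+\lfloor(y_1-x)\epsilon^{-2}\rfloor,\qquad
\hat g=\hat t+\hat n+\lfloor a/\epsilon\rfloor
\]
and the function $E=w^{-\hat g-\hat n}(1-w)^{\hat n}\varphi^{\hat t}$. Write
$\hat t_k,n_k,g_k,E_k$ for the data of $(t_k,x_k,a_k)$, and $n'_r,g'_r,E'_r$ for the data of
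$(0,y_r,h(y_r))$. Let $N=n'_{J+1}=\max_kn_k$, and start from
$G(0,j)=g'_r-1$ for $n'_r<j\le n'_{r+1}$. Theorem~\ref{thm:PM}(i) gives
\begin{equation}\label{eq:prelimit}
\PP\bigl(G(\hat t_k,n_k)<g_k,\ 1\le k\le m\bigr)=\oint\tau\dd\mu,
\end{equation}
with these $E_k$ in \eqref{eq:P}. For small $\epsilon$ the exponents show the following.
\begin{enumerate}
\item[(R0)] The ratios $E_k/E_l$ for $t_k<t_l$, $E'_r/E_l$, and $E'_r/E'_s$ for $r<s$ are
holomorphic at $0$.
\item[(R1)] The ratio $E_k/E_l$ is holomorphic at $1$ if $t_k=t_l$ and $k<l$.
\end{enumerate}

Consider functions that are meromorphic near $|w|\le2$ with poles only at $0$ and $1$. Let
$\sfp_1$ be the principal part at $1$, let $\bar P=\sfp+\sfp_1$, and let $P=1-\bar P$. On the
circle $|w|=2$, $P$ retains the nonnegative Laurent coefficients. Let $\mathcal H$ be
the range of $P$, and set
\[
\mathcal Q=\bigoplus_{k=1}^m\operatorname{span}\{(1-w)^{-i}:1\le i\le N-n_k\},\qquad
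\mathcal Y=\mathcal H^m\oplus\mathcal Q .
\]
For a constant matrix $\sC$, let $[\sC]$ be multiplication by
$(\sC_{kl}E_k/E_l)_{k,l}$, and let $W_\sC=P[\sC]P$. Note that $[\sC][\sC']=[\sC\sC']$.

Let $V$ be the span of the functions $f_j(Y_j(0))$. On functions with a pole of order at most
$N$ at $1$, let $\Pi$ be the projection onto $V$ along the functions holomorphic
at $1$. For $F\in\mathcal Y$, define
\[
\iota F=\sum_lE_l^{-1}F_l,\qquad(\mathbf K_0F)_k=(1-z_k)E_k\Pi\iota F .
\]

\begin{lemma}\label{lem:reform}
For small $\epsilon$,
\begin{equation}\label{eq:reform}
\tau=\det\Bigl(I+W_\sA^{-1}\bigl(P[\sA]\bar P[\sB]P-P\mathbf K_0[\sB]P\bigr)W_\sB^{-1}\Bigr)_{\mathcal H^m}.
\end{equation}
\end{lemma}

\begin{proof}
All determinants below are those of finite-rank perturbations of the identity.

\step{Step 1: Sylvester's identity.}
We have $z_k\cP_k=1-(1-z_k)E_k^{-1}(1-\sfp)E_k$. For $f\in V$, applying these factors in
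turn gives $z_1\cdots z_m\cP f=f+\iota F$, where
\[
F_k=-(1-z_k)(1-\sfp)E_k\Bigl(f+\sum_{l<k}E_l^{-1}F_l\Bigr).
\]
Equivalently, $\mathcal O_0F=-((1-z_k)(1-\sfp)E_kf)_k$, where
$\mathcal O_0=(1-\sfp)[\sA]$ is a unitriangular operator on $\mathcal Y$. Since
$\ell_i\Pi=\ell_i$, we have $\det Z=\det(\Pi\cP)_V$. Sylvester's identity then gives
\[
\tau=\prod_kz_k^{n_k-N}\det(\mathcal O_0^{-1}\mathcal O)_{\mathcal Y},\qquad
\mathcal O=(1-\sfp)([\sA]-\mathbf K_0).
\]
The operator $W_\sA\oplus I$ is also lower unitriangular, and it differs from $\mathcal O_0$ by an operator of
finite rank. We may therefore replace $\mathcal O_0$ by $W_\sA\oplus I$.

\step{Step 2: The rows in $\mathcal Q$.}
Since $1-\Pi$ removes the pole at $1$, we have $\sfp_1E_k\Pi=\sfp_1E_k$. Therefore
\[
\sfp_1\mathcal O=\operatorname{diag}(z)\,\sfp_1[\sC],\qquad
\sC_{kl}=\delta_{kl}-(z_k^{-1}-1)\one_{l>k}.
\]
Removing $\operatorname{diag}(z)$ from these rows produces the factor
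$\prod_kz_k^{N-n_k}$, which cancels the prefactor.

\step{Step 3: Equal times.}
The sums of the entries \eqref{eq:AB} telescope:
\begin{equation}\label{eq:tele}
\sum_{j>k}\sB_{jl}=\prod_{j>k:\ t_j<t_l}z_j^{-1}\quad(0\le k<l).
\end{equation}
It follows that $\sC\sB=\sC_0$, where $(\sC_0)_{kl}=\sC_{kl}\one_{t_k=t_l}$. By (R1),
$\sfp_1[\sC]=\sfp_1[\sC_0]\sfp_1[\sB^{-1}]$. The operator $\sfp_1[\sC_0]$ is unitriangular on
$\mathcal Q$ and can be removed. Thus
\[
\tau=\det\bigl((W_\sA\oplus I)^{-1}\mathcal O'\bigr),\qquad
\mathcal O'=P([\sA]-\mathbf K_0)+\sfp_1[\sB^{-1}].
\]

\step{Step 4: Elimination of $\mathcal Q$.}
By (R0), $[\sB]$ preserves $\mathcal Y$. The operator $[\sB](W_\sB\oplus I)^{-1}$ is an
upper unitriangular finite-rank perturbation of the identity, so we may
multiply by it on the right. Now
$\mathcal O'[\sB]=P([\sA]-\mathbf K_0)[\sB]+\sfp_1$ is block triangular, and its block on
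$\mathcal Q$ is the identity. Its block on $\mathcal H^m$ is
$W_\sA W_\sB+P[\sA]\bar P[\sB]P-P\mathbf K_0[\sB]P$. This proves \eqref{eq:reform}.
\end{proof}

We next make the last term of \eqref{eq:reform} explicit. For $n'_r<j\le n'_{r+1}$ and
$i=j-n'_r$, we have $E'_rf_j(Y_j(0))=w^{i-1}(1-w)^{-i}$. These functions span the
principal parts at $1$ of order at most $n'_{r+1}-n'_r$. So
$1-(E'_r)^{-1}\sfp_1E'_r$ lowers the order of a pole at $1$ from $n'_{r+1}$ to $n'_r$ by
subtracting an element of $V$. Since $n_1'=0$,
\[
1-\Pi=\bigl(1-(E'_1)^{-1}\sfp_1E'_1\bigr)\cdots\bigl(1-(E'_J)^{-1}\sfp_1E'_J\bigr).
\]
By \eqref{eq:tele} with $k=0$, the column sums of $\sB$ are the $\nu_l$. We expand the product
and use (R0) to replace $\sfp_1$ by $\bar P$. This gives
\begin{equation}\label{eq:chain}
(P\mathbf K_0[\sB]P)_{kl}=(1-z_k)\nu_l\sum_{s\ge1}(-1)^{s-1}\sum_{r_1<\dots<r_s}
P\frac{E_k}{E'_{r_1}}\bar P\frac{E'_{r_1}}{E'_{r_2}}\bar P\cdots\bar P\frac{E'_{r_s}}{E_l}P .
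\end{equation}

\subsection{The scaling limit}

Put $w=2e^\eta$, and divide each $E$ by its value at $w=2$. This conjugates the operator in
\eqref{eq:reform} by a constant diagonal matrix. In the basis $e^{j\eta}$, a ratio
$E/E'$ acts by convolution. Let $c_j$ be its coefficient of $e^{j\eta}$, and let
$(t,x,a)$ be the triple of $E$ minus the triple of $E'$.

\begin{lemma}\label{lem:asym}
Suppose $t>0$ or $t=0<x$. If $\epsilon j\to u$, then
$\epsilon^{-1}c_j\to\sS_{t,x}(a+u)$. For each large $\rho$ and all small $\epsilon$,
\[
|\epsilon^{-1}c_j|\le Ce^{-\rho\epsilon j-\epsilon|j|},\qquad j\in\Z .
\]
If $t>0$, the same holds for the coefficient of $e^{-j\eta}$ in $E'/E$, with limit
$\sS_{t,-x}(a+u)$.
\end{lemma}

\begin{proof}
Let $\hat t,\hat n,\hat g$ now denote the differences of the integer data. Then
\begin{align*}
\log(E/E')&=-\hat g\eta+\hat n\log(2-e^{-\eta})-\hat t\log(2-e^\eta)\\
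&=(\hat t+\hat n-\hat g)\eta+(\hat t-\hat n)\eta^2+(\hat t+\hat n)\eta^3+O(\epsilon^{-3}\eta^4).
\end{align*}
At $\eta=\epsilon\zeta$ this tends to $t\zeta^3/3+x\zeta^2-a\zeta$.

We compute $c_j$ on the segment $\eta=\epsilon\rho+\mathrm i\vartheta$, $|\vartheta|\le\pi$. Let
$s=1-\cos\vartheta$ and
\[
\gamma_\pm=4e^{\pm\epsilon\rho}(2-e^{\pm\epsilon\rho})^{-2}=4\pm12\epsilon\rho+O(\epsilon^2).
\]
Then $|2-e^{\pm\eta}|^2=(2-e^{\pm\epsilon\rho})^2(1+\gamma_\pm s)$. So $\log|E/E'|$ differs
from its value at $\vartheta=0$ by
\[
-\frac{\hat t}2\log\frac{1+\gamma_+s}{1+\gamma_-s}-\frac{\hat t-\hat n}2\log(1+\gamma_-s).
\]
For small $\epsilon$, the first logarithm is at least $2\epsilon\rho s$ and the second lies in
$[s,4s]$. The expression is therefore at most $-c\vartheta^2/\epsilon^2$, provided
$t\rho>12|x|$ or $t=0<x$. Dominated convergence in $\vartheta/\epsilon$ gives the limit and the bound
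$|\epsilon^{-1}c_j|\le Ce^{-\rho\epsilon j}$. Using this bound with $\rho\pm1$ gives the stated one.

Finally, $(E'/E)(-\eta)$ is $(E/E')(\eta)$ with $\hat t$ and $\hat n$ exchanged. This exchange reverses
the sign of $x$.
\end{proof}

\begin{lemma}\label{lem:wedges}
Theorem~\ref{thm:FP}(i) holds when $h$ is finite at only finitely many points.
\end{lemma}

\begin{proof}
\step{The probability.}
Let $L(y;t,x)$ be the last passage value from $(1,\hat n(0,y)+1)$ to
$(\hat t,\hat n(t,x))$. Dauvergne and Vir\'ag \cite{DV21} proved that geometric last passage
percolation converges to the directed landscape. For $q=\frac14$, their theorem gives
\[
\epsilon\bigl(L(y;t,x)-\hat t-\hat n(t,x)+\hat n(0,y)\bigr)\Longrightarrow\mathcal L(y,0;x,t),
\]
jointly over finitely many $(y;t,x)$. Since
$G(\hat t_k,n_k)=\max_r\{g'_r-1+L(y_r;t_k,x_k)\}$, the variables
$\epsilon(G(\hat t_k,n_k)-\hat t_k-n_k)$ converge jointly to $\hh(t_k,x_k)$. Each limit is a
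maximum of finitely many rescaled Tracy--Widom variables, and so has no atoms. Hence the left
side of \eqref{eq:prelimit} converges to the desired probability.

\step{The determinant.}
View the matrix of \eqref{eq:reform} as a step kernel in $u=\epsilon j$. After the
terminating Neumann series for $W_\sA^{-1}$ and $W_\sB^{-1}$ are expanded, this kernel is a finite sum of
convolution chains. Lemma~\ref{lem:asym} applies to every ratio that occurs. The kernels of
$W_\sA-I$ and $W_\sB^\top-I$ converge to $\kappa_+$ and $\kappa_-$, under the bound
\eqref{eq:kbound} with $j=0$. The kernel of $P[\sA]\bar P[\sB]P$ converges to $\mathbf H$.

In a chain of \eqref{eq:chain} with rescaled internal variables $\xi_i<0$, the summand is at most
$C\exp(-\rho(u+v)+2\rho\xi_s-\sum_i|\xi_i-\xi_{i+1}|)$. So \eqref{eq:chain} converges
to $\mathbf K$, with $K^h(t,x,u;t',x',v)$ replaced by
\begin{multline}\label{eq:limchain}
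\sum_{s\ge1}(-1)^{s-1}\sum_{r_1<\dots<r_s}\int_{\xi_i\le h(y_{r_i})}
\sS_{t,x-y_{r_1}}(u-\xi_1)\\
\times\prod_{i<s}\sS_{0,y_{r_i}-y_{r_{i+1}}}(\xi_i-\xi_{i+1})\
\sS_{t',y_{r_s}-x'}(v-\xi_s)\dd\xi .
\end{multline}
The full kernel therefore converges pointwise and is bounded by $Ce^{-\rho(u+v)}$, uniformly
for $|z_k|=\frac12$. By Hadamard's inequality the Fredholm series converges, with a uniform bound.

\step{Identification of the kernel.}
It remains to show that \eqref{eq:limchain} equals $K^h$. Split $\{r_1,\dots,r_s\}$ into
$R_+$, where $y_r\ge0$, and $R_-$, where $y_r<0$. Use the semigroup property to insert a
variable $b$ at position $0$. The integral becomes
$\int\Theta_+(R_+)\Theta_-(R_-)\dd b$, where for any $Y\ge\max_r|y_r|$,
\[
\Theta_+(R)=\E_b\Bigl[\sS_{t,x-Y}(u-B(Y))\prod_{r\in R}\one_{B(|y_r|)\le h(y_r)}\Bigr],
\]
and $\Theta_-$ is the same expression with $(t',-x',v)$ in place of $(t,x,u)$. Here we used that
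$\sS_{t,x-y}(u-B(y))$ is a martingale in $y$. In particular
$\Theta_+(\emptyset)=\sS_{t,x}(u-b)$. By inclusion--exclusion and optional stopping,
\[
\sum_{R_+\ne\emptyset}(-1)^{|R_+|-1}\Theta_+(R_+)
=\E_b\bigl[\sS_{t,x-Y}(u-B(Y))\one_{\sigma_+\le Y}\bigr]=\sS^+_{t,x}(u,b),
\]
and similarly for $\Theta_-$. The cases $R_-=\emptyset$, $R_+=\emptyset$, and both sets
nonempty give the three terms of \eqref{eq:Kh}.
\end{proof}

\subsection{General initial data}

\begin{proof}[Proof of Theorem~\ref{thm:FP}(i)]
Choose a countable set $\mathcal D\ni0$ such that the points $(y,h(y))$ with $y\in\mathcal D$ are
dense in the graph of $h$ over $\{h>-\infty\}$. Let $h_n$ equal $h$ at the first $n$ points of
$\mathcal D$, and $-\infty$ elsewhere. Since $\mathcal L$ is continuous, the
corresponding fixed points increase to $\hh$. The probabilities in (i) therefore
decrease to the probability for $h$.

Write $B=b+B_0$, and regard the hitting times as functions of $b$. Those of $h_n$
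decrease to limits $\sigma^\infty_\pm(b)\ge\sigma_\pm(b)$. Suppose that $b'>b$, $y>0$ and
$b'+B_0(y)\le h(\pm y)$. Then $b+B_0(y')<h(\pm y')$ for points $\pm y'\in\mathcal D$ with
$y'$ arbitrarily close to $y$. For $\sigma_+$, the case $y=0$ is covered because $0\in\mathcal D$.
Hence
\[
\sigma_\pm(b)\le\sigma_\pm^\infty(b)\le\sigma_\pm(b')\qquad\text{for all }b'>b .
\]
The function $\sigma_\pm$ is monotone in $b$, so $\sigma^\infty_\pm(b)=\sigma_\pm(b)$ for all but
countably many $b$. By Fubini's theorem, for almost every $b$ this equality holds almost surely.

By \eqref{eq:integrand}, the integrands defining $\sS^\pm$ are bounded uniformly in $n$,
and they tend to zero as $\sigma\to\infty$. So $\sS^\pm$ for $h_n$ converges to $\sS^\pm$ for $h$, for almost every $b$.
The bound of Lemma~\ref{lem:seed} is uniform in $n$. Thus $K^{h_n}\to K^h$
pointwise, under the bound $Ce^{-\rho(u+v)}$. The functions $\kappa_\pm$ do not depend on
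the profile. Hadamard's inequality gives bounded convergence of $D$, and
Lemma~\ref{lem:wedges} completes the proof.
\end{proof}

\subsection{Multipoint equation}

Define elements of $\mathcal E$ by
\[
f_\xi(u)=\bigl((1-z_k)\psi_\xi(t_k,x_k,a_k+u)\bigr)_k,\qquad
g_\xi(u)=\bigl(\nu_k\,\phi_\xi(t_k,x_k,a_k+u)\bigr)_k .
\]
When $D_0\ne0$, define $K$ on $L^2(\mathcal X)$, $\Psi\colon\C^m\to L^2(\mathcal X)$ and
$\Phi\colon L^2(\mathcal X)\to\C^m$ by the kernels
\[
K(\xi,\xi')=\mathcal G(f_\xi,g_{\xi'}),\qquad\Psi(\xi)=\alpha(f_\xi)^\top,\qquad\Phi(\xi')=\beta(g_{\xi'}),
\]
with $\alpha,\beta$ from Lemma~\ref{lem:disp}. By \eqref{eq:factor},
$\mathbf K(u,v)=\int f_\xi(u)g_\xi(v)^\top\dd\xi$. Factoring out $I+M$ and applying
Sylvester's identity gives
\begin{equation}\label{eq:DD0}
D=D_0\det(I-K)_{L^2(\mathcal X)} .
\end{equation}
Where $D_0D\ne0$, set
\begin{equation}\label{eq:A}
\A=\Phi(I-K)^{-1}\Psi .
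\end{equation}
At $z=\one$ we have $D_0=D=1$, so $\A$ is defined outside a proper analytic subset. Near
$z=\one$, the Neumann series shows that $\A$ does not depend on the weight $\omega$. By analytic continuation the same is true for all $z$.

\begin{proof}[Proof of Theorem~\ref{thm:FP}(ii)]
The functions $\kappa_\pm$ depend only on differences of the coordinates. So $\mathcal G$,
$\alpha$, $\beta$ and $D_0$ are unchanged when all the points are translated together, and
$\pa_\bt,\pa_\bx,\pa_\ba$ act only on $f=f_\xi$ and $g=g_{\xi'}$. By Lemma~\ref{lem:seed},
\[
\pa_\ba f=f',\quad\pa_\bx f=f'',\quad\pa_\bt f=-\tfrac13f''',\qquad
\pa_\ba g=g',\quad\pa_\bx g=-g'',\quad\pa_\bt g=-\tfrac13g''' .
\]
The bounds stated before \eqref{eq:factor} make $\Psi,\Phi$ smooth in $L^2$, and $K$ smooth in
trace norm. The linear equations of Theorem~\ref{thm:Darboux}(b) for $\Psi$ and $\Phi$
follow at once.

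For the kernel identities, write $\mathcal G_{ij}=\mathcal G(f^{(i)},g^{(j)})$.
Lemma~\ref{lem:disp} says that $\mathcal G_{i+1,j}+\mathcal G_{i,j+1}$ is the kernel of
$-\pa_\ba^i\Psi\,\pa_\ba^j\Phi$. Hence
\begin{align*}
\pa_\ba K&=\mathcal G_{10}+\mathcal G_{01}=-\Psi\Phi,\\
\pa_\bx K&=\mathcal G_{20}-\mathcal G_{02}=\Psi\,\pa_\ba\Phi-\pa_\ba\Psi\,\Phi,\\
\pa_\bt K&=-\tfrac13(\mathcal G_{30}+\mathcal G_{03})
=\tfrac13\bigl(\pa_\ba^2\Psi\,\Phi-\pa_\ba\Psi\,\pa_\ba\Phi+\Psi\,\pa_\ba^2\Phi\bigr).
\end{align*}
Theorem~\ref{thm:Darboux}(b) now gives \eqref{eq:KP}. By \eqref{eq:DD0} and Jacobi's
formula,
\[
\pa_\ba\log D=\operatorname{tr}\bigl((I-K)^{-1}\Psi\Phi\bigr)=\operatorname{tr}\A .\qedhere
\]
\end{proof}

\begin{remark}
When all the thresholds increase together, $\mathbf K\to0$ and $D\to D_0$. The limit $D_0$
does not depend on $h$. So $\operatorname{tr}\A$ determines $D$, and through
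Theorem~\ref{thm:FP}(i) it determines the joint distribution.
\end{remark}

\end{document}
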